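# Smooth classification of critically hyperbolic Anosov actions of rank one simple Lie groups and their lattices

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $G$ be a simple Lie group of real rank one, with split subgroup $a_t$ normalized so that the simple root is $e^t$. Apart from two cases of low codimension, we show that a volume-preserving Anosov action of $G$ on a closed manifold is $C^\infty$ algebraic if and only if $a_t$ contracts the stable directions at least as fast as $e^{-t/2}$. The statement fails if this rate is weakened by a factor $t$. For an action of a cocompact lattice, the corresponding bound forces the manifold to be flat, the action to be affine and the lattice to be arithmetic.

## 1. Introduction

Anosov actions of semisimple groups of higher rank are very rigid. Goetze and Spatzier classified the volume-preserving Cartan actions of these groups and their lattices [8]. Brown, Rodriguez Hertz and Wang treated lattice actions on nilmanifolds [4], and Damjanović, Spatzier, Vinhage and Xu treated totally Anosov actions of the ambient group [6]. Recently Lee and Maldonado proved that a volume-preserving action of a lattice in a higher rank simple group is affine as soon as one element is Anosov [12]. All of this work rests on superrigidity.

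For $\mathrm{SL}(2,\mathbb R)$ and $\mathrm{SO}(n,1)$ superrigidity is false, and there are Anosov actions which are not algebraic. One can still ask which dynamical property distinguishes the algebraic ones. We show that a single inequality does, on a manifold of arbitrary topology and with no hypothesis on multiplicities.

Let $G$ be a connected simple Lie group of real rank one with finite center. Let $a_t=\exp(th)$ be a split one parameter subgroup, normalized so that the least positive eigenvalue of $\operatorname{ad}h$ is $1$. For $\mathrm{SL}(2,\mathbb R)$ this means $a_t=\operatorname{diag}(e^{t/2},e^{-t/2})$. Manifolds are closed and connected, and actions and volumes are $C^\infty$. We freely replace $G$ by a finite cover.

*Definition* 1.1. A locally free action of $G$ on $X$ is *Anosov* if there is a continuous $a_t$-invariant splitting $TX=E^s\oplus E^0\oplus E^u$, where $E^0$ is tangent to the orbits of the centralizer of $a_t$, and $E^s$, $E^u$ are uniformly contracted and expanded. Let $N$ be the normal bundle of the $G$ orbits, which we assume to be nonzero. Let $F^-,F^+\subset N$ be the images of $E^s,E^u$. The action is *critically hyperbolic* if
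$$\|Da_t|_{F^-}\|\le Ce^{-t/2}\qquad\text{for all }t\ge0. \tag{$*$}$$

*Definition* 1.2. An action is *algebraic* if, on a finite cover, it is $C^\infty$ conjugate to an action by left translations on $C\backslash H/\Delta$. Here $H$ is a connected Lie group, $\Delta$ is a cocompact lattice, $G$ acts through a homomorphism $G\to H$, and $C$ is a compact subgroup which centralizes the image of $G$ and acts freely on $H/\Delta$.

THEOREM 1.3. *Consider a volume-preserving Anosov action of $G$ on $X$. Assume that $\operatorname{rank}N\ne2$ if $\mathfrak g=\mathfrak{sl}(2,\mathbb R)$, and that $\operatorname{rank}N\neq4$ if $\mathfrak g=\mathfrak{sl}(2,\mathbb C)$. Then the action is algebraic if and only if it is critically hyperbolic.*

*Moreover, in every codimension, $(*)$ implies that $\mathfrak g=\mathfrak{so}(n,1)$ for some $n$, and $(*)$ never holds with $o(e^{-t/2})$ on the right.*

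*Example* 1.4.

1. Let $\Gamma\subset\mathrm{Spin}(n,1)$ be a cocompact lattice preserving a lattice in a sum of spin representations. The suspension of the resulting action on a torus is critically hyperbolic.

2. The geodesic flow of a compact complex hyperbolic manifold extends to a critically hyperbolic action of $\mathrm{SU}(1,1)$. Its orbits are the unit tangent bundles of the complex geodesics. So the actions in Theorem 1.3 need not be suspensions.

3. The rate is sharp. Let $\mathcal O$ be an order in an indefinite quaternion division algebra over $\mathbb Q$, and let $\Gamma\subset\mathrm{SL}(2,\mathbb R)$ be torsion free of finite index in its group of elements of norm one. Choose a cocycle $b$ of $\Gamma$, with values in the elements of $\mathcal O$ of trace zero, whose real cohomology class is nonzero. Then $\gamma\mapsto(1+\varepsilon b(\gamma))\gamma$ acts on $\mathcal O[\varepsilon]/(\varepsilon^2)\cong\mathbb Z^8$, hence on $\mathbb T^8$. The suspension is Anosov and satisfies $\|Da_t|_{F^-}\|\le C(1+t)e^{-t/2}$. Traces are local coordinates on Teichmüller space, so $\operatorname{tr}(b(\gamma)\gamma)\ne0$ for some $\gamma$. This element has a Jordan block on its stable space. Thus $(*)$ fails, and the action is not algebraic.

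For lattices there are no exceptions, and hyperbolicity need not be assumed separately. Metrize the symmetric space of $G$ so that $t\mapsto a_to$ is a unit speed geodesic, and put $|\gamma|=d(o,\gamma o)$. Write $s_1\ge s_2\ge\cdots$ for singular values.

THEOREM 1.5. *Let $\Gamma\subset G$ be a cocompact lattice acting on a manifold $M$ of dimension $2m>0$ and preserving a volume. Suppose that for some $c>0$,*
$$s_m(D_x\gamma)\ge c\,e^{|\gamma|/2}\qquad\text{for all }\gamma\in\Gamma,\ x\in M.$$
*Then*

1. *$M$ carries a smooth flat Riemannian metric for which $\Gamma$ acts by affine maps,*

2. *the linear part of this action is the product of a representation of $G$ and a commuting compact part, and*

3. *$\mathfrak g=\mathfrak{so}(n,1)$ and $\Gamma$ is arithmetic.*

In the symplectic case $(*)$ follows from the value of one entropy. Let $G=\mathrm{SL}(2,\mathbb R)$, and suppose that $N$ has rank $2m$ and carries a continuous invariant symplectic form. The $G$-translates of $F^+$ form a circle of pairwise transverse Lagrangian subbundles. Following [5], we call the action *maximal* if their triples have Maslov index $\pm m$.

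THEOREM 1.6. *Every maximal Anosov action of $\mathrm{SL}(2,\mathbb R)$ preserving a smooth probability $\mu$ satisfies $h_\mu(a_1)\ge1+m/2$. If equality holds and $m\ge2$, the action is algebraic.*

Equality holds in Example 1.4(2).

These results do not describe the actions which violate $(*)$. We also do not know whether the invariant volume, or the two exclusions in Theorem 1.3, can be removed.

The main step, in Section 2, is a substitute for cocycle superrigidity. Condition $(*)$ makes the boundary map of the normal bundle Lipschitz, and we show that it must then come from a representation. Differentiating a boundary map is an idea of Mostow, and our use of ergodicity on pairs of boundary points follows the approach of Bader and Furman [1]. Lipschitz limit sets of linear representations are studied in [17]. To pass from measurable to continuous data we use the algebra generated by the stable projections, as in [12], which builds on [10].

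In Section 3 we prove smoothness with wave front sets, a tool used for Anosov actions in [7]. We then integrate an invariant framing, as in [8], [12] and [18].

Theorem 1.3 may be compared with Hamenstädt's characterization of locally symmetric spaces by hyperbolic rank [9]. Theorem 1.6 is a nonlinear relative of the entropy rigidity theorems for surface group representations [16], [20]. Maximal measurable cocycles are studied in [19].

## 2. Superrigidity at the critical rate

In this section we consider only continuous linear actions on vector bundles.

2.1. *Preliminaries.* Let $S$ be a finite cover of $\mathrm{SL}(2,\mathbb R)$. Its Lie algebra $\mathfrak s$ has a basis $h,e_+,e_-$ with $[h,e_\pm]=\pm e_\pm$. Put $a_t=\exp(th)$. Let $P$ be the normalizer of $\exp(\mathbb Re_+)$, let $w$ be a Weyl element, and let $\partial=S/P$ be the circle, with $\xi_+=P$ and $\xi_-=wP$. If $(\xi,\eta)=g(\xi_+,\xi_-)$, put $h_{\xi\eta}=\operatorname{Ad}(g)h$. We make two assumptions.

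(A1) $S$ acts continuously on a compact metric space $X$, preserving an ergodic probability $\mu$ of full support. The action lifts to a continuous linear action on a vector bundle $N$.

(A2) There is a continuous $a_t$-invariant splitting $N=F^+\oplus F^-$ with $\|a_{\mp t}|_{F^\pm}\|\le Ce^{-t/2}$ for $t\ge0$.

THEOREM 2.1. *Under* (A1) *and* (A2) *there is a continuous family of representations $\Phi_x:\mathfrak s\to\operatorname{End}(N_x)$, which we also regard as representations of $S$, such that*

1. *$g\,\Phi_x(Z)\,g^{-1}=\Phi_{gx}(\operatorname{Ad}(g)Z)$,*

2. *the eigenvalues of $\Phi_x(h)$ lie in $\frac12+\mathbb Z$, and*

3. *the maps $k(g)=\Phi_{gx}(g)^{-1}\circ g:N_x\to N_{gx}$ are uniformly bounded.*

By (1), the maps $k(g)$ commute with $\Phi$ and define a second action of $S$ on $N$.

The proof has three steps. First we attach to almost every $x$ an algebraic group of symmetries of the boundary map, whose neutral part acts isometrically on the slowest directions. Next we show that this group is reductive and that the boundary map is an orbit of its $\mathfrak s$ factor. Finally we recover $\Phi$ from the boundary map by a formula independent of $x$, which gives continuity.

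The bundle $F^+$ consists of the vectors contracted by $a_{-t}$. For $p\in P$ the set $\{a_{-t}pa_t:t\geq0\}$ is bounded, so $F^+$ is $P$-invariant. Similarly $wF^+=F^-$. Hence
$$F_{g\xi_+}(x)=g\,F^+(g^{-1}x)$$
defines a continuous equivariant family of subspaces, with $N_x=F_\xi(x)\oplus F_\eta(x)$ whenever $\xi\ne\eta$.

By Moore's theorem $a_t$ is ergodic. Let $N=\bigoplus N_\lambda$ be its Oseledets decomposition. By (A2) no exponent lies in $(-\frac12,\frac12)$. Let $\Lambda(x)\in\mathfrak s\oplus\mathfrak{gl}(N_x)$ have first component $h$ and act on $N_\lambda(x)$ by $\lambda$. Put $\Lambda_{\xi\eta}(x)=g\Lambda(g^{-1}x)g^{-1}$ for $(\xi,\eta)=g(\xi_+,\xi_-)$. Then $F_\xi$ is the sum of the positive eigenspaces of $\Lambda_{\xi\eta}$.

By Fubini's theorem, an equivariant statement holds at $(x,\xi_+,\xi_-)$ for almost every $x$ if and only if it holds at almost every $(x,\xi,\eta)$. We use this without further comment.

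LEMMA 2.2. *For every $x$ the curve $\xi\mapsto F_\xi(x)$ is Lipschitz. For almost every $(x,\xi,\eta)$ its derivative at $\xi$ has weight $-1$ under $\Lambda_{\xi\eta}(x)$.*

*Proof.* Write $F_{\exp(se_-)\xi_+}(x)$ as the graph of $T_x(s):F^+(x)\to F^-(x)$. Equivariance gives
$$a_t\,T_x(s)\,a_{-t}=T_{a_tx}(e^{-t}s).$$
Taking $s=\pm1$ and using (A2), we get $\|T_x(s)\|\le C'|s|$ for $|s|\le1$ and all $x$. Translating by a maximal compact subgroup shows that the curve is Lipschitz.

So $D(x)=T_x'(0)$ exists almost everywhere and is bounded. Since $a_tD(x)a_{-t}=e^{-t}D(a_tx)$ for all real $t$, it lies in the Oseledets space of exponent $-1$. □

LEMMA 2.3. *There is a measurable inner product $q$ on $N_{1/2}\oplus N_{-1/2}$, invariant under $w$ and the center of $S$, such that $\|a_tv\|_q=e^{\pm t/2}\|v\|_q$ for $v\in N_{\pm1/2}$.*

*Proof.* On $N_{1/2}$ the maps $b_t=e^{t/2}a_{-t}$, $t\ge0$, are uniformly bounded and have zero exponents. Let $q_0$ be the restriction of a continuous metric on $N$. The forms $b_t^*q_0$ are uniformly bounded, and $\int\log\det(b_t^*q_0/q_0)\,d\mu=0$.

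By the Markov–Kakutani theorem, their closed convex hull in $L^2$ contains a form $q$ fixed by every $b_t^*$. Concavity of $\log\det$ and Fatou's lemma give $\int\log\det(q/q_0)\,d\mu\ge0$, so $q$ is positive definite almost everywhere. Average it over the finite center, which contains $w^2$, and transport it to $N_{-1/2}$ by $w$. □

2.2. *Symmetries of the boundary map.*

PROPOSITION 2.4. *For almost every $x$ there is a real algebraic group $H_x\subset\operatorname{Aut}(\mathfrak s)\times\mathrm{GL}(N_x)$, with Lie algebra $\mathfrak h$, such that*

1. *$\mathfrak h$ projects onto $\mathfrak s$,*

2. *the points $(\xi,F_\xi(x))$ lie in one $H_x$ orbit for almost all $\xi$, and*

3. *for almost every $(\xi,\eta)$ we have $\Lambda_{\xi\eta}\in\mathfrak h$, and the elements of $\mathfrak h\cap\mathfrak{gl}(N_x)$ which commute with $\Lambda_{\xi\eta}$ are skew-symmetric, for a suitable inner product, on its eigenspaces with eigenvalues $\pm\frac12$.*

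*Proof.* Let $\tilde N=N\oplus N^*$. The metric $q$ induces a metric on $\tilde N_{1/2}=N_{1/2}\oplus(N_{-1/2})^*$. Let $q^*\in\operatorname{Sym}^2\tilde N_{1/2}$ be its dual. Define $y_+(x)$ to consist of the point $\xi_+$, the flag of subspaces $N_{\ge\lambda}(x)$, and the subspace
$$\mathbb R\,(q^*,e_+)+\tilde N_{>1/2}\cdot\tilde N_{\ge1/2}\ \subset\ \operatorname{Sym}^2\tilde N_x\oplus\mathfrak s.$$
It is a point of a product $Y_x$ of Grassmannians.

We claim that $y_+$ is $P$-equivariant. The flag is defined by growth under $a_{-t}$, so it is $P$-invariant. The flow $a_t$ multiplies both $q^*$ and $e_+$ by $e^t$. For $u\in\exp(\mathbb Re_+)$, let $\delta(u,x)$ be the distance between $uq^*_x$ and $q^*_{ux}$ in the space of metrics on $\tilde N_{\ge1/2}/\tilde N_{>1/2}$. Then $\delta(u,x)=\delta(a_{-t}ua_t,a_{-t}x)$. By Lusin's theorem the right side tends to $0$ in measure as $t\to\infty$. So $\delta=0$, and the claim follows.

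We obtain an equivariant family $y_\xi(x)\in Y_x$. Embed $Y_x$ in projective space in the standard way. Let $I_d(x)$ be the space of forms of degree $d$ which vanish at $y_\xi(x)$ for almost every $\xi$. Let $Z_x$ be the common zero set of all the $I_d(x)$, and let $H_x$ be its stabilizer. The spaces $I_d(x)$ are measurable and equivariant. By ergodicity there is one $d$ such that $I_d(x)$ defines $Z_x$ for almost every $x$.

An invariant measurable subbundle is the sum of its intersections with the Oseledets spaces. Hence $\Lambda(x)$ preserves $I_d(x)$, which gives $\Lambda_{\xi\eta}\in\mathfrak h$.

The projection of $\mathfrak h$ to $\mathfrak s$ is a nonzero subalgebra which depends equivariantly on $x$. Its distribution is an $S$-invariant probability on a Grassmannian of $\mathfrak s$. By the Borel density theorem it is an ideal [21, §3.2]. This proves (1).

The group $S$ is ergodic on $X\times\partial\times\partial$, and algebraic actions have locally closed orbits [21, §3.1]. Therefore, in any measurable framing of $N$, the triple $(I_d(x),y_\xi(x),y_\eta(x))$ lies almost surely in one orbit of $\operatorname{Aut}(\mathfrak s)\times\mathrm{GL}(N_x)$. So for almost every $x$, almost all pairs $(y_\xi,y_\eta)$ lie in one $H_x$ orbit $\mathcal O$. This proves (2).

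A polynomial which vanishes at almost all these pairs vanishes on $Z_x\times Z_x$, by Fubini's theorem. Hence $\dim\mathcal O\ge2\dim Z_x$. Let $\mathfrak l_\xi\subset\mathfrak h$ be the stabilizer of $y_\xi$. It has codimension at most $\dim Z_x$, while $\mathfrak l_\xi\cap\mathfrak l_\eta$ has codimension $\dim\mathcal O$. Consequently
$$\mathfrak h=\mathfrak l_\xi+\mathfrak l_\eta. \tag{1}$$

Take $(\xi,\eta)=(\xi_+,\xi_-)$, and let $z\in\mathfrak h\cap\mathfrak{gl}(N_x)$ commute with $\Lambda$. Both stabilizers contain $\Lambda$, so they are graded by $\operatorname{ad}\Lambda$. By Equation 1 we can write $z=z_++z_-$, with $z_\pm\in\mathfrak l_{\xi_\pm}$ commuting with $\Lambda$. Their $\mathfrak s$ components are opposite multiples of $h$. After subtracting multiples of $\Lambda$ we may assume that both are zero.

Then $z_+q^*$ lies both in $\operatorname{Sym}^2\tilde N_{1/2}$ and in $\tilde N_{>1/2}\cdot\tilde N_{\ge1/2}$, so it vanishes. Thus $z_+$ is skew for $q$ on $N_{1/2}$ and on $N_{-1/2}$. Since $q$ is $w$-invariant, the same holds for $z_-$. This proves (3). □

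2.3. *Homogeneity of the boundary map.*

PROPOSITION 2.5. *For almost every $x$ there is a representation of $\mathfrak s$ on $N_x$, with weights in $\frac12+\mathbb Z$, such that for all $\xi\ne\eta$ the space $F_\xi(x)$ is the sum of the positive eigenspaces of $h_{\xi\eta}$.*

*Proof.* Fix $x$ for which Lemma 2.2 and Proposition 2.4 hold, and omit it from the notation. Call $(\xi,\eta)$ *good* if their conclusions hold there. Let $\mathfrak u\subset\mathfrak h$ be the Lie algebra of the unipotent radical. Then $\mathfrak h/\mathfrak u=\mathfrak s\oplus\mathfrak r$, where $\mathfrak r$ is the image of $\mathfrak h\cap\mathfrak{gl}(N)$. For a good pair, write the image of $\Lambda_{\xi\eta}$ as $h_{\xi\eta}+\Lambda'$ with $\Lambda'\in\mathfrak r$.

*Step* 1: *passing to composition factors.* Let $N'\subset N$ be $\mathfrak h$-invariant. For a good pair, $N'$ is $\Lambda_{\xi\eta}$-invariant, so $N'=(N'\cap F_\xi)\oplus(N'\cap F_\eta)$. Hence $\dim(N'\cap F_\xi)=\frac12\dim N'$ for almost every $\xi$. By semicontinuity the dimension is at least this for every $\xi$, and transversality forces equality.

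Intersection with $N'$ is a smooth map on the manifold of subspaces meeting $N'$ in a given dimension. So on each composition factor $W$ of the $\mathfrak h$-module $N$ we obtain a Lipschitz curve $F^W_\xi$ of pairwise complementary subspaces. Put $c(\xi)=(\xi,F^W_\xi)$.

*Step* 2: *$c$ is $S$-equivariant.* Almost all of the points $c(\xi)$ lie in finitely many orbits of the identity component of $H$. At a point of density where $c$ is differentiable, $c'(\xi)$ is tangent to such an orbit. Choose $\eta$ so that $(\xi,\eta)$ is good. Since $c'(\xi)$ has weight $-1$, we have
$$c'(\xi)=(Z+Y)\cdot c(\xi)$$
with $Z\in\mathfrak s$ and $Y\in\mathfrak r$ both of weight $-1$. In particular $[\Lambda',Y]=-Y$.

Let $W_\lambda$ be the eigenspaces of $\Lambda_{\xi\eta}$. The element $\Lambda'$ lifts to an element of $\mathfrak h\cap\mathfrak{gl}(N)$ commuting with $\Lambda_{\xi\eta}$. By Proposition 2.4(3), its eigenvalues on $W_{\pm1/2}$ are imaginary. But $\Lambda'=\Lambda_{\xi\eta}-h_{\xi\eta}$ is diagonalizable over $\mathbb R$. So $\Lambda'$ vanishes on $W_{\pm1/2}$.

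As $Y$ maps $W_{1/2}$ to $W_{-1/2}$, the relation $[\Lambda',Y]=-Y$ gives $YW_{1/2}=0$. For $\lambda>\frac12$, the space $YW_\lambda\subset W_{\lambda-1}$ lies in $F_\xi^W$, because there are no eigenvalues in $(-\frac12,\frac12)$. Hence $Y\cdot c(\xi)=0$, and $c'(\xi)\in\mathfrak s\cdot c(\xi)$.

The Borel subalgebra of $\xi$ has nonnegative weights, so it fixes $c(\xi)$. Thus $\mathfrak s\cdot c(\xi)$ is a line projecting isomorphically to $T_\xi\partial$. It follows that $c$ is almost everywhere tangent to the flow of the rotation subgroup. Being Lipschitz, $c$ is equivariant under rotations. One of its points is fixed by a Borel subalgebra, so $c$ is $S$-equivariant.

*Step* 3: *$\Lambda'$ acts trivially on $W$.* As an $\mathfrak s$-module, $W$ is isotypic. If $v\in W$ has $h$-weight $-j\le0$, then $wv$ is a nonzero multiple of $e_+^{2j}v$. So if $v\in F^W_{\xi_+}$, then $wv\in F^W_{\xi_+}\cap F^W_{\xi_-}=0$. Therefore $F^W_{\xi_+}$ has only positive weights and $F^W_{\xi_-}$ only negative ones. These spaces span $W$. Hence $0$ is not a weight, all weights lie in $\frac12+\mathbb Z$, and $F^W_\xi$ is the positive space of $h_{\xi\eta}$.

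For a good pair, $\Lambda_{\xi\eta}\ge\frac12$ on $F^W_\xi$ and $\Lambda_{\xi\eta}\le-\frac12$ on $F^W_\eta$. So $\Lambda'\ge0$ on the $\frac12$-eigenspace of $h_{\xi\eta}$, and $\Lambda'\le0$ on the $(-\frac12)$-eigenspace. Since $\Lambda'$ commutes with $\mathfrak s$, it vanishes on $W$.

*Step* 4: *$\mathfrak u=0$.* Fix a good pair, and use a basis $h,e_\pm$ of $\mathfrak s$ adapted to it. Choose a reductive complement $\mathfrak s\oplus\mathfrak r$ to $\mathfrak u$ which contains the semisimple element $\Lambda$. Under this complement, $N$ is the direct sum of its composition factors. By Step 3, $\Lambda$ acts as $h$, with weights in $\frac12+\mathbb Z$.

The $\mathfrak s$-module $\mathfrak u\subset\operatorname{End}(N)$ has integral weights. If it is nonzero, it contains an element $z\ne0$ of weight $0$ in an irreducible submodule. For some constant $\beta$,
$$\beta z=[e_+,[e_-,z]]=e_+e_-z-e_+ze_--e_-ze_++ze_-e_+. \tag{2}$$
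On $N_{\pm1/2}$ the operator $z$ is both nilpotent and skew, hence zero.

Suppose that $z$ vanishes on $N_{j-1}$ and $N_j$, where $j\ge\frac12$. Equation 2 gives $e_-ze_+=0$ on $N_j$. Now $e_+:N_j\to N_{j+1}$ is onto and $e_-:N_{j+1}\to N_j$ is injective. So $z$ vanishes on $N_{j+1}$. By induction, and by symmetry for negative weights, $z=0$. This contradiction shows that $\mathfrak u=0$.

Thus $\mathfrak s\subset\mathfrak h$ acts on $N$, and $\Lambda_{\xi\eta}$ acts as $h_{\xi\eta}$ for all good pairs. The proposition follows for all pairs by continuity. □

2.4. *Continuity.*

LEMMA 2.6. *Let $V$ be a finite dimensional $\mathfrak s$-module with weights in $\frac12+\mathbb Z$. Let $\pi_{\xi\eta}$ be the projection onto the positive eigenspaces of $h_{\xi\eta}$ along the negative ones. The algebra generated by the $\pi_{\xi\eta}$ contains the image of $\mathfrak s$.*

*Proof.* Choose an inner product for which the image of $\mathfrak s$ is closed under transposition. The algebra is then unital and closed under transposition, so it equals its double commutant. Its commutant is an $\mathfrak s$-submodule of $\operatorname{End}(V)$, and it suffices to show that $\mathfrak s$ acts trivially on it.

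Otherwise the commutant contains a lowest weight vector $z$ of weight $-l$, with $l\geq1$. This $z$ commutes with $e_-$. Take a nonzero component $z:V'\to V''$ between irreducible summands with highest weights $\kappa'$ and $\kappa''$. It is nonzero on the highest weight line of $V'$. Hence it is nonzero on the line of weight $j$ whenever $|j|\le\kappa'$ and $j-l\ge-\kappa''$.

For $j=\max(\frac12,l-\kappa'')$, it sends a positive weight to a negative one. So $z$ does not commute with $\pi_{\xi_+\xi_-}$, a contradiction. □

*Proof of Theorem* 2.1. Apply Lemma 2.6 to the sum of all irreducible modules of even dimension at most $\operatorname{rank}N$. For each $Z$ in a basis of $\mathfrak s$ we get a polynomial $p_Z$ in finitely many $\pi_{\xi\eta}$ which equals $Z$ on all these modules.

Define $\Phi_x(Z)$ by substituting in $p_Z$ the projections of $N_x$ onto $F_\xi(x)$ along $F_\eta(x)$. This is continuous in $x$, and almost everywhere it is the representation of Proposition 2.5. Since $\mu$ has full support, $\Phi_x$ is a representation with the same properties for every $x$. The formula shows that such a representation is determined by the spaces $F_\xi(x)$. Their equivariance therefore gives (1), and (2) is clear.

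By (A2), the maps $k(a_t)$, $t\geq0$, are bounded on the weight space $-\frac12$ of $\Phi(h)$. They commute with $\Phi$, and this weight space generates $N$ under $\Phi$. So they are bounded on $N$. For $t\le0$ use the weight $\frac12$. The Cartan decomposition of $S$ now gives (3). □

## 3. Actions of rank one groups and their lattices

Throughout this section, $G$ has an Anosov action on $X$ preserving a smooth probability $\mu$. Passing to a finite cover, we assume that every finite dimensional representation of $\mathfrak g$ integrates to $G$. The group acts on sections of bundles by $(g\sigma)(x)=g\,\sigma(g^{-1}x)$.

3.1. *Smooth geometric structures.* The goal of this subsection is the following.

THEOREM 3.1. *If the action is critically hyperbolic, there exist*

1. *a $C^\infty$ family of representations $\Phi_x:\mathfrak g\to\operatorname{End}(N_x)$, with $h$-weights in $\frac12+\mathbb Z$ and $g\Phi(Z)=\Phi(\operatorname{Ad}(g)Z)$, and*

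2. *a $C^\infty$ metric on $N$*

*such that $Dg=\Phi(g)k(g)$ on $N$, where $k$ is an isometric action of $G$ commuting with $\Phi$.*

All of the regularity comes from one lemma.

LEMMA 3.2. *Let $\mathcal E\to X$ be a smooth vector bundle with a smooth lift of the $G$ action, such that $\|a_t\|\le Ce^{\kappa t}$ for $t\ge0$. Let $\sigma$ be a bounded measurable section with $a_t\sigma=e^{\kappa t}\sigma$, whose $G$-translates span a finite dimensional space. Then $\sigma$ agrees almost everywhere with a $C^\infty$ section.*

*Proof.* We first show that the wave front set of $\sigma$ annihilates $E^u$. Put $b_t=e^{-\kappa t}a_t$, and let $B(y):\mathcal E_y\to\mathcal E_{a_1y}$ be the map induced by $b_1$. For a smooth section $\tau$,
$$(b_n\tau)(y)=B(a_{-1}y)\cdots B(a_{-n}y)\,\tau(a_{-n}y).$$
On an unstable plaque, every derivative of $a_{-j}$ of positive order is $O(e^{-\theta j})$, for some $\theta>0$. When we differentiate the product $r$ times along the plaque, the undifferentiated factors $B$ form at most $r+1$ blocks, each of norm at most $C$. Hence, uniformly over plaques,
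$$\|b_n\tau\|_{C^r(\text{plaque})}\le C_r\big(\|\tau\|_{C^0}+e^{-\theta n}\|\tau\|_{C^r}\big).$$

Choose uniformly bounded smooth sections $\tau_i\to\sigma$ in $L^1$, and integers $n_i$ with $e^{-\theta n_i}\|\tau_i\|_{C^i}\le1$. The sections $\sigma_i=b_{n_i}\tau_i$ converge to $\sigma$ in $L^1$, because $b_n\sigma=\sigma$ and the $b_n$ are uniformly bounded. For each $r$, they are uniformly $C^r$ along unstable plaques.

The conditional measures of $\mu$ on unstable plaques have densities which are uniformly $C^\infty$ along the plaques [15], [13]. Work in a small chart with a cutoff $\chi$, and let $\zeta$ range over a closed cone of covectors which do not annihilate $E^u$. Integrating by parts on each plaque gives
$$\int\chi\,\sigma_i\,e^{-\sqrt{-1}\langle\zeta,y\rangle}\,d\mu(y)=O(|\zeta|^{-r})$$
for every $r$, uniformly in $i$. The estimate passes to $\sigma$. Thus $\operatorname{WF}(\sigma)\subset(E^u)^\perp$, and so $\operatorname{WF}(g\sigma)\subset(gE^u)^\perp$ for all $g\in G$.

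The translates $gE^u$ span $TX$. Indeed, they include $E^u$ and $E^s$, and they contain the conjugates of the positive root spaces, which span $\mathfrak g$. So, given a nonzero covector $\zeta$, the set of $g$ for which $\zeta\notin(gE^u)^\perp$ is open and nonempty. Matrix coefficients are analytic, so $\sigma$ is a linear combination of sections $g\sigma$ with $g$ in this set. Hence $\zeta\notin\operatorname{WF}(\sigma)$. The wave front set is empty, and $\sigma$ is smooth. □

In particular a bounded $G$-invariant function is smooth. Its differential vanishes on $E^s$, $E^u$ and $E^0$, so it is constant. Thus $G$ is ergodic, and by Moore's theorem so is every noncompact closed subgroup.

*Proof of Theorem* 3.1. *A continuous $\Phi$.* Let $\mathfrak g_j$ be the eigenspaces of $\operatorname{ad}h$. Each nonzero $u\in\mathfrak g_1$ lies in a subalgebra $\mathfrak s_u\cong\mathfrak{sl}(2,\mathbb R)$ spanned by $u$, $h$ and an element of $\mathfrak g_{-1}$, and these subalgebras generate $\mathfrak g$. A Weyl element exchanges $F^+$ and $F^-$, so $(*)$ gives (A2). Theorem 2.1 then provides continuous representations $\Phi^u$ of $\mathfrak s_u$. The section $\Lambda=\Phi^u(h)$ does not depend on $u$, since its eigenspaces are determined by growth under $a_t$.

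Let $\mathcal S$ be the algebra spanned by the continuous sections $\sigma$ of $\operatorname{End}(N)$ which satisfy $a_t\sigma=e^{\lambda t}\sigma$ for some real $\lambda$. Such a section is bounded, so Theorem 2.1(3) forces $[\Lambda,\sigma]=\lambda\sigma$. For given $\lambda$ it is determined by its value at a point with dense orbit. Hence $\mathcal S$ is finite dimensional. It contains every $\Phi^u(\mathfrak s_u)$.

The bounded action $k^u$ of Theorem 2.1 induces a uniformly bounded, strongly continuous representation on the continuous sections of $\operatorname{End}(N)$. Under it, $a_t$ fixes $\mathcal S$ pointwise. By Mautner's lemma the whole group of $\mathfrak s_u$ fixes $\mathcal S$ pointwise. In terms of the original action, this says that $\mathfrak s_u$ preserves $\mathcal S$ and acts on it by $\operatorname{ad}\circ\Phi^u$. Therefore $G$ preserves $\mathcal S$.

The Lie subalgebra of $\mathcal S$ generated by the $\Phi^u(\mathfrak s_u)$ is thus a perfect central extension of $\mathfrak g$. Hence it is isomorphic to $\mathfrak g$. We obtain a homomorphism $\Phi:\mathfrak g\to\mathcal S$ extending every $\Phi^u$, with $g\sigma=\Phi(g)\sigma\Phi(g)^{-1}$ for $\sigma\in\mathcal S$. The action $k(g)=\Phi(g)^{-1}Dg$ commutes with $\Phi$. It is bounded on $\{a_t\}$, hence on $G$.

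*Smoothness of $\Phi$.* The unital algebra generated by $\Phi(\mathfrak g)$ has the form $\bigoplus_i\operatorname{End}_{D_i}(V_i)$, where the $V_i$ are irreducible real $\mathfrak g$-modules and $D_i=\operatorname{End}_{\mathfrak g}(V_i)$. Let $N=\bigoplus N^i$ be the corresponding continuous decomposition. Order it so that the largest $h$-weights $\kappa_i$ of the $V_i$ are nonincreasing.

Suppose inductively that $N'=\bigoplus_{j\ge i}N^j$ is a smooth subbundle. On $\operatorname{End}(N')$ we have $\|a_t\|\le Ce^{2\kappa_it}$. Let $\mathcal T\subset\operatorname{End}_{D_i}(V_i)$ be the subspace of weight $2\kappa_i$. It consists of the maps with image in the highest weight space which vanish on all weight spaces except the lowest. By Lemma 3.2, every $g\mathcal Tg^{-1}$ consists of smooth sections.

For $(g,g')$ in a dense open set, $g'V_i^{\rm top}$ is complementary to the common kernel of $g\mathcal Tg^{-1}$, where $V_i^{\rm top}$ is the highest weight space. For such a pair, the products of $g\mathcal Tg^{-1}$ with $g'\mathcal Tg'^{-1}$ span $g\mathcal Tg'^{-1}$. These spaces together span a nonzero two sided ideal, which must be all of $\operatorname{End}_{D_i}(V_i)$. So $\Phi|_{N^i}$ and the projection $N'\to N^i$ are smooth. The kernel of that projection is then smooth, and the induction continues.

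*The metric.* The action $k$ is now smooth and bounded. Fix a continuous metric $q_0$ on $N$. For each $x$, take the circumcenter of the bounded set $\{(k(g)^*q_0)_x:g\in G\}$ in the symmetric space of metrics on $N_x$. This is a measurable $k$-invariant metric, uniformly comparable to $q_0$. By Lemma 3.2, applied to the action $k$ with $\kappa=0$, it is smooth. □

3.2. *Algebraic actions.* Assume $(*)$, and let $\Phi$ and the metric be as in Theorem 3.1. All the $N_x$ are isomorphic to one $\mathfrak g$-module $V$. The group $\operatorname{Aut}_{\mathfrak g}(V)$ acts properly on the inner products on $V$. The metric on $N$ defines a continuous $G$-invariant map from $X$ to the quotient space, and this map is constant by ergodicity.

So we may fix an inner product on $V$ such that the isometric $\mathfrak g$-isomorphisms $f:V\to N_x$ form a smooth principal bundle $Q\to X$. Its structure group $K$ is compact and commutes with $G$ on $V$.

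The group $L=G\times K$ acts locally freely on $Q$ by $(g,c)f=k(g)\circ f\circ c^{-1}$. Let $\omega$ be the $V$-valued $1$-form on $Q$ which projects a tangent vector at $f$ to $N$ and then applies $f^{-1}$. Since $Dg=\Phi(g)k(g)$, it satisfies $l^*\omega=l\circ\omega$ for $l\in L$. Its kernel is tangent to the $L$ orbits.

The Lie algebra $\mathfrak l=\mathfrak g\oplus\mathfrak k$ acts faithfully on $V$. Its first prolongation $\mathfrak l^{(1)}$ is the kernel of
$$\delta:\operatorname{Hom}(V,\mathfrak l)\to\Lambda^2V^*\otimes V,\qquad(\delta A)(v,v')=A(v)v'-A(v')v.$$
We have $\mathfrak k^{(1)}=0$, as for every algebra of skew-symmetric maps. We also use the following case of the classification due to Cartan and to Kobayashi and Nagano [11]: an irreducible complex subalgebra of $\mathfrak{sl}(W)$ with nonzero first prolongation is $\mathfrak{sl}(W)$ or $\mathfrak{sp}(W)$.

LEMMA 3.3. *We have $\mathfrak l^{(1)}=0$ unless $(\mathfrak g,V)$ is $(\mathfrak{sl}(2,\mathbb R),\mathbb R^2)$ or $(\mathfrak{sl}(2,\mathbb C),\mathbb C^2)$.*

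*Proof.* Let $0\ne A\in\mathfrak l^{(1)}$. Suppose that $V=V'\oplus V''$ is a nontrivial invariant decomposition. For $v'\in V'$ and $v''\in V''$ we have $A(v')v''=A(v'')v'\in V'\cap V''=0$. So on $V''$ the $\mathfrak g$ component of $A(v')$ agrees with an element of $\mathfrak k$, and hence commutes with $\mathfrak g$. As $\mathfrak g$ acts faithfully on $V''$, this component is zero. The same holds for $A(v'')$. Thus $A\in\mathfrak k^{(1)}=0$, a contradiction. So $V$ is irreducible.

If $V$ is absolutely irreducible, the classification gives $\mathfrak l=\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$. Since $\mathfrak g$ has rank one, $\dim V=2$.

Otherwise $V$ has an invariant complex structure $J$. By symmetry $A$ is complex bilinear, so it takes values in the ideal $\mathfrak l\cap J\mathfrak l$. This ideal meets $\mathfrak k$ trivially. Indeed, if $Y\in\mathfrak k$ and $JY\in\mathfrak l$, then $JY$ commutes with $\mathfrak g$, so $Y$ and $JY$ are both skew and $Y=0$. Hence the ideal is $\mathfrak g$, which is therefore $\mathfrak{sl}(2,\mathbb C)$ acting holomorphically, and $A\in\mathfrak g^{(1)}$. By the first paragraph $V$ is irreducible under $\mathfrak g$, and the classification gives $V=\mathbb C^2$. □

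*Proof of Theorem* 1.3. Suppose first that the action is algebraic. Then $Da_t$ is given by $\operatorname{Ad}(a_t)$ on a quotient of the Lie algebra of $H$. The element $2h$ is the neutral element of an $\mathfrak{sl}_2$-triple. So $h$ is diagonalizable with eigenvalues in $\frac12\mathbb Z$, and $(*)$ follows.

Now assume $(*)$. By Theorem 3.1, $-\frac12$ is a weight of $V$, so the rate $e^{-t/2}$ is attained. If $\mathfrak g_2\ne0$, then $h$ itself would be the neutral element of an $\mathfrak{sl}_2$-triple and would have integral weights. So $\mathfrak g_2=0$, that is, $\mathfrak g=\mathfrak{so}(n,1)$. This proves the last assertions of the theorem.

By Lemma 3.3, $\delta$ is injective. Choose an $L$-invariant complement $\mathcal C$ to its image. A complement to $\ker\omega$ in $T_fQ$ is identified with $V$ by $\omega$, and the restriction of $d\omega$ to it is an element of $\Lambda^2V^*\otimes V$. Changing the complement by $A\in\operatorname{Hom}(V,\mathfrak l)$ changes this element by $\pm\delta A$. So there is a unique complement for which it lies in $\mathcal C$. These complements form a smooth $L$-invariant distribution.

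For $v\in V$, let $B_v$ be the vector field in this distribution with $\omega(B_v)=v$. For $Z\in\mathfrak l$, let $Z^\sharp$ generate the action of $\exp(-tZ)$. Together these fields frame $Q$, and
$$[Z^\sharp,Z'^\sharp]=[Z,Z']^\sharp,\qquad[Z^\sharp,B_v]=B_{Zv},\qquad[B_v,B_{v'}]=B_{T(v,v')}+R(v,v')^\sharp. \tag{3}$$
Here $s=(T,R)$ is a smooth $L$-equivariant map from $Q$ to $\Lambda^2V^*\otimes(V\oplus\mathfrak l)$.

Since $Q$ is compact, every value of $s$ has a bounded $G$ orbit, and is therefore fixed by $G$. So $s$ is $G$-invariant. If $v$ has $h$-weight $\lambda$, it follows that
$$(B_vs)(f)=e^{\lambda t}(B_vs)(a_tf)\qquad\text{for all }t.$$
As $\lambda\ne0$ and $B_vs$ is bounded, $B_vs=0$. Thus $s$ varies only along the $K$ orbits, and its image is a single $K$ orbit.

Let $Q_0$ be a component of a level set of $s$. Let $C$ be the identity component of the stabilizer in $K$ of that value of $s$. The fields $B_v$, together with the fields coming from $G$ and $C$, are tangent to $Q_0$ and frame it. By Equation 3 they have constant structure coefficients there.

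Since $Q_0$ is compact, they generate a connected Lie group $H$ of diffeomorphisms of $Q_0$ [14]. This group acts transitively, with discrete cocompact stabilizer $\Delta$. It contains $C$ and the image of $G$, and these commute. Finally $C$ acts freely on $Q_0=H/\Delta$, and $C\backslash H/\Delta\to X$ is a $G$-equivariant finite covering. □

3.3. *Actions of lattices.*

*Proof of Theorem* 1.5. Let $X=(G\times M)/\Gamma$ be the suspension. Its normal bundle $N$ is identified with the $G$-invariant bundle tangent to the fibers of $X\to G/\Gamma$. Up to bounded factors, $Da_t|_N$ is the derivative of some $\gamma$ with $|\gamma|=|t|+O(1)$. Applying the hypothesis to $\gamma$ and to $\gamma^{-1}$, we get for $t\geq0$
$$s_m(Da_t|_N)\ge c'e^{t/2},\qquad s_{m+1}(Da_t|_N)\le C'e^{-t/2}.$$

A uniform exponential gap between $s_m$ and $s_{m+1}$ implies a dominated splitting $N=F^+\oplus F^-$ with both summands of rank $m$ [3, Th. A]. For large $t$, the conorm on $F^+$ is comparable to $s_m$, and the norm on $F^-$ is comparable to $s_{m+1}$. So the suspension is Anosov and critically hyperbolic. Theorem 3.1 applies, and $\mathfrak g=\mathfrak{so}(n,1)$.

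Repeat the construction of the fields $B_v$, now using only complements tangent to the fibers of $Q\to G/\Gamma$. Two such complements differ by an element of $\operatorname{Hom}(V,\mathfrak k)$. Since $\mathfrak k^{(1)}=0$, no exceptional case arises. We obtain a smooth $\Gamma$-invariant connection on $M$ for which $\Phi$ and the metric are parallel. As before, its torsion $T\in\Lambda^2V^*\otimes V$ and curvature $R\in\Lambda^2V^*\otimes\mathfrak k$ are fixed by $G$ at each frame.

The space $\Lambda^2V^*\otimes V$ has no zero weight, so $T=0$. Give $V$ a $K$-invariant inner product for which the weight spaces are orthogonal. For weight vectors $v,v'$, the operator $R(v,v')$ vanishes unless their weights are opposite, and opposite weights are distinct. In that case the Bianchi identity gives
$$\langle R(v,v')z,z'\rangle=\langle R(z,z')v,v'\rangle=0,$$
because $R(z,z')\in\mathfrak k$ preserves weight spaces. Hence $R=0$. So the connection is the Levi-Civita connection of a flat metric, which proves (1). In a parallel frame on the universal cover of $M$, the linear part of a lift of $\gamma$ lies in $\Phi(\gamma)K$. This proves (2).

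By Bieberbach's theorem the translations in $\pi_1(M)$ form a lattice in $V$, and all these linear parts preserve it. Their Zariski closure $\mathbf H$ is therefore defined over $\mathbb Q$, and $\mathbf H(\mathbb R)^0\subset\Phi(G)K$. The resulting homomorphism $\mathbf H(\mathbb R)^0\to\operatorname{Ad}(G)$ has compact kernel, and it is onto by the Borel density theorem. The image of the integer points is discrete and contains a subgroup of finite index in the lattice $\operatorname{Ad}(\Gamma)$. So the two groups are commensurable, and $\Gamma$ is arithmetic [2], [21, §6.1]. □

3.4. *Maximal actions.*

*Proof of Theorem* 1.6. The spaces $F_\xi$ of Section 2.1 are defined for every Anosov action of $\mathrm{SL}(2,\mathbb R)$. They are Lagrangian, because the symplectic form $\Omega$ is invariant and they are contracted by conjugates of $a_t$.

Parametrize $\partial\setminus\{\xi_-\}$ by $s\mapsto\exp(se_-)\xi_+$. Write the corresponding Lagrangian as the graph of $T_x(s):F^+\to F^-$, and let $q_x(s)$ be the quadratic form $\Omega(v,T_x(s)v)$ on $F^+\cong N/F^-$.

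For $r<s$ the form $q_x(s)-q_x(r)$ is nondegenerate, by transversality. So its signature is constant, and it is the Maslov index of a triple. After changing the sign of $\Omega$ if necessary, maximality says that this form is positive definite. Using a continuous density on $N/F^-$, put
$$D_x(r,s)=\det\big(q_x(s)-q_x(r)\big)^{1/m}.$$

The stabilizer $P^-$ of $\xi_-$ acts on $N/F^-$ and on the parameter $s$, and the differences $q_x(s)-q_x(r)$ are equivariant. Let $j(p,x)$ be the Jacobian of $p\in P^-$ on $N/F^-$. Then
$$D_x(r,s)=j(p,x)^{2/m}D_{px}(pr,ps).$$
The map $p\mapsto\int\log j(p,x)\,d\mu$ is a homomorphism. It vanishes on $\exp(\mathbb Re_-)$, which consists of commutators, and it takes the value $\lambda t$ at $a_t$. By Pesin's formula, $h_\mu(a_1)=1+\lambda$.

Put $\ell=\int\log D_x(0,1)\,d\mu$. The element $\exp(e_-)$ acts on the parameter by $s\mapsto s+1$, and $a_{\log2}$ acts by $s\mapsto s/2$. Hence
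$$\int\log D_x(1,2)\,d\mu=\ell,\qquad\int\log D_x(0,2)\,d\mu=\ell+\frac{2\lambda}m\log2.$$
Minkowski's determinant inequality gives
$$D_x(0,2)\ge D_x(0,1)+D_x(1,2)\ge2\sqrt{D_x(0,1)D_x(1,2)}. \tag{4}$$
Taking logarithms and integrating, we find $\lambda\ge m/2$.

If $\lambda=m/2$, both inequalities in Equation 4 are equalities for every $x$. Then the forms $q_x(1)$ and $q_x(2)-q_x(1)$ are proportional and have the same determinant, so $q_x(2)=2q_x(1)$. By equivariance, $a_{\log2}$ multiplies lengths on $F^+$ by exactly $\sqrt2$ in the continuous metric $q_x(1)$. Conjugating by a Weyl element gives $(*)$, and Theorem 1.3 applies when $m\ge2$. □

## References

[1] U. Bader and A. Furman, Boundaries, rigidity of representations, and Lyapunov exponents, *Proc. ICM* (Seoul, 2014), arXiv:1404.5107.

[2] A. Borel and Harish-Chandra, Arithmetic subgroups of algebraic groups, *Ann. of Math.* 75 (1962).

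[3] J. Bochi and N. Gourmelon, Some characterizations of domination, *Math. Z.* 263 (2009).

[4] A. Brown, F. Rodriguez Hertz and Z. Wang, Global smooth and topological rigidity of hyperbolic lattice actions, *Ann. of Math.* 186 (2017).

[5] M. Burger, A. Iozzi, F. Labourie and A. Wienhard, Maximal representations of surface groups: symplectic Anosov structures, *Pure Appl. Math. Q.* 1 (2005).

[6] D. Damjanović, R. Spatzier, K. Vinhage and D. Xu, The Zimmer program for partially hyperbolic actions, arXiv:2211.08195.

[7] D. Fisher, B. Kalinin and R. Spatzier, Global rigidity of higher rank Anosov actions on tori and nilmanifolds, *J. Amer. Math. Soc.* 26 (2013).

[8] E. R. Goetze and R. J. Spatzier, Smooth classification of Cartan actions of higher rank semisimple Lie groups and their lattices, *Ann. of Math.* 150 (1999).

[9] U. Hamenstädt, A geometric characterization of negatively curved locally symmetric spaces, *J. Differential Geom.* 34 (1991).

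[10] A. Katok, J. Lewis and R. Zimmer, Cocycle superrigidity and rigidity for lattice actions on tori, *Topology* 35 (1996).

[11] S. Kobayashi and T. Nagano, On filtered Lie algebras and geometric structures II, III, *J. Math. Mech.* 14 (1965).

[12] H. Lee and A. Maldonado, On the classification of volume-preserving Anosov actions by higher-rank lattices, arXiv:2611.36597.

[13] R. de la Llave, J. M. Marco and R. Moriyón, Canonical perturbation theory of Anosov systems and regularity results for the Livšic cohomology equation, *Ann. of Math.* 123 (1986).

[14] R. Palais, A global formulation of the Lie theory of transformation groups, *Mem. Amer. Math. Soc.* 22 (1957).

[15] Ya. Pesin and Ya. Sinai, Gibbs measures for partially hyperbolic attractors, *Ergodic Theory Dynam. Systems* 2 (1982).

[16] R. Potrie and A. Sambarino, Eigenvalues and entropy of a Hitchin representation, *Invent. Math.* 209 (2017).

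[17] M. B. Pozzetti, A. Sambarino and A. Wienhard, Anosov representations with Lipschitz limit set, *Geom. Topol.* 27 (2023).

[18] F. Rodriguez Hertz and Z. Wang, Real-analytic actions of higher-rank lattices preserving an ergodic volume, arXiv:2611.27557.

[19] A. Savini, Algebraic hull of maximal measurable cocycles of surface groups into Hermitian Lie groups, arXiv:2004.04965.

[20] Z. Yao, Entropy rigidity for maximal representations, arXiv:2601.03585.

[21] R. J. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser, 1984.
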